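\documentclass[11pt]{article}

\usepackage[letterpaper, margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}

\newcommand{\eqdef}{\stackrel{\rm def}{=}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cube}{\{0,1\}}
\newcommand{\topic}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{On pseudorandom generators for monotone formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an unconditional pseudorandom generator with seed length $\widetilde{O}(\sqrt{n})$ that fools $n$-variable monotone formulas of any polynomial size with any constant error. The best previous generators for this class were those for general formulas, which become trivial at size $n^3$. Writing $s$ for the size and $\eps$ for the error, we prove the following.
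\begin{itemize}
\item[(\emph{i})] Every $k$-wise uniform distribution $\eps$-fools monotone formulas of size $s$, for some $k = O(\eps^{-1}\sqrt{n}\,\log(s/\eps))$. In particular, monotone $\mathsf{NC}$ is fooled with seed length $\sqrt{n}\cdot\mathsf{poly}(\log n)$.
\item[(\emph{ii})] If $s$ exceeds a fixed polynomial in $n$ and $\eps$ is below a fixed constant, then this value of $k$ is optimal up to a constant factor, as long as it is at most $n$. Moreover, the seed length is within a factor $O(\log n)$ of the point at which any explicit generator would yield an $s^{\Omega(1)}$ lower bound on the size of \emph{general} formulas for a function in $\mathsf{NP}$.
\end{itemize}
The first result is proved by truncating the density of the monotone coupling of two product distributions, and bounding its spectral norm on the rectangles defined by the formula.
\end{abstract}

\section{Introduction and motivation}

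We show that bounded independence fools monotone formulas of size up to $2^{n^{1/2-\gamma}}$, for every fixed $\gamma>0$, and we determine how much independence is needed. No restriction is placed on the depth of the formula or on the number of times it reads a variable. To our knowledge, no explicit generator with seed length $o(n)$ and small constant error was known even for monotone formulas of size $n^4$.

We first recall why the known monotone lower bounds have not led to such a generator.

\topic{Hardness versus randomness for monotone computation.} Superpolynomial lower bounds for monotone circuits and formulas go back to \cite{Raz85, KW90}, and strongly exponential ones are known for formulas \cite{PR17}. For many models, lower bounds can be converted into pseudorandom generators by the method of Nisan and Wigderson \cite{NW94}. Karakostas, Kinne, and van Melkebeek \cite{KKM12} investigated whether monotone lower bounds can be used for derandomization, and found an obstacle. A generator that fools monotone circuits also fools general circuits, with an error that is larger by a factor polynomial in $n$. Thus very small error is out of reach without general circuit lower bounds. Their reduction leaves open the case of constant error.

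In that case there is a second obstacle. Rossman \cite{Ros15} gave explicit monotone functions that polynomial-size monotone formulas cannot compute on more than a $1/2+n^{-1/2+\gamma}$ fraction of the inputs. This is nearly optimal, since every monotone function agrees with a constant, a variable, or majority on a $1/2+\Omega(\log n/\sqrt{n})$ fraction \cite{OW13}. But the hybrid argument of \cite{NW94} needs advantage below $1/n$ in order to output $n$ bits. No monotone function is hard enough for it.

\topic{Known generators.} One may ignore monotonicity and use a generator for De Morgan formulas of size $s$. The best known seed length is $s^{1/3+o(1)}$, due to Impagliazzo, Meka, and Zuckerman \cite{IMZ19} (see also \cite{HHTT21}). Polylogarithmic seeds are available for circuits of constant depth \cite{NW94, Baz09, Bra10} and for read-once formulas \cite{FK18}. We refer to \cite{HH24} for a survey.

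\topic{Bounded independence and monotone functions.} Benjamini, Gurel-Gurevich, and Peled \cite{BGP12} asked how much independence is needed to fool a given monotone function. Among other examples, they showed that a majority of $\sqrt{n}$ disjoint majorities requires $\Omega(\sqrt{n})$-wise independence. For an arbitrary formula of size $s$ and constant error, $O(\sqrt{s})$-wise independence suffices, because the formula has a pointwise approximating polynomial of that degree \cite{Rei11}. This says nothing for $s\ge n^2$.

Bounded independence has recently been used in monotone circuit lower bounds, through derandomized sunflower lemmas \cite{CFM25, CFM26, She26}. In particular, Sheshadri \cite{She26} analyzes monotone DNFs under bounded independence by passing to a sparser product distribution. We also change the bias. The difference is that those lower bounds compare inputs of very different densities, whereas a generator for the uniform distribution requires a change of bias smaller than $1/\sqrt{n}$.

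\subsection{Our Results}

A distribution $\nu$ on $\cube^n$ \emph{$\eps$-fools} a boolean function if the probabilities of acceptance under $\nu$ and under the uniform distribution differ by at most $\eps$. It is \emph{$k$-wise uniform} if every set of at most $k$ coordinates is uniformly distributed. The remaining definitions are in Section~\ref{s:notation}.

\begin{theorem}[Bounded independence fools monotone formulas]\label{t:upper}
Let $n,s\ge 2$ and $0<\eps<1$. If
$$
k\;\ge\; 2\left\lceil \frac{\sqrt{n}}{\eps}\,\ln\frac{4s}{\eps^2}\right\rceil,
$$
then every $k$-wise uniform distribution on $\cube^n$ $\eps$-fools every monotone formula of size at most $s$. Consequently, these formulas are $\eps$-fooled by an explicit generator with seed length
$$
O\big(\eps^{-1}\sqrt{n}\,\log(s/\eps)\log n\big).
$$
\end{theorem}

A monotone circuit of depth $d$ unfolds into a formula of size at most $2^d$. For constant $\eps$, such circuits are therefore fooled with seed length $O(d\sqrt{n}\log n)$. This is $\widetilde{O}(\sqrt{n})$ for monotone $\mathsf{NC}$, and it is sublinear for all $d=o(\sqrt{n}/\log n)$. By trying all seeds, one can deterministically estimate the acceptance probability of a polynomial-size monotone formula, within any additive constant, in time $2^{O(\sqrt{n}\log^2 n)}$.

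Theorem~\ref{t:upper} is proved in Section~\ref{s:upper}. For $p<q$, the $p$-biased and $q$-biased product distributions can be coupled so that $x_i\le y_i$ for all $i$. There need not be such a coupling for $k$-wise independent distributions. As a substitute, we keep only the terms of degree at most $k/2$ in the density of the coupling. The resulting matrix has entries of both signs, and it no longer vanishes on the pairs with $x_i>y_i$. However, its restriction to these pairs has spectral norm $\exp(-\Omega((q-p)k))$. It is essential that this exponent is linear in $q-p$: we will take $q-p$ of order $\eps/\sqrt{n}$, and a quadratic dependence would force $k>n$.

Measuring a matrix on the rectangles of a formula is a method of Razborov \cite{Raz90}, who used rank. Pitassi and Robere \cite{PR17} applied it to matrices defined through their Fourier expansions. The version for the squared spectral norm, which is the one we need, is due to Laplante, Lee, and Szegedy \cite{LLS06}. What is new here is the choice of the matrix and its use in comparing acceptance probabilities.

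Our second result shows that there is little room for improvement. For a map $G\colon\cube^r\to\cube^n$, define a function on $2n$ bits by
$$
\mathsf{Cons}_G(I,z)=1 \quad\Longleftrightarrow\quad \text{some output of $G$ agrees with $z$ on all coordinates in $I$},
$$
where $z\in\cube^n$ and $I\subseteq[n]$ is given by its characteristic vector. For an explicit family of generators, these functions define a language in $\mathsf{NP}$.

\begin{theorem}[Limits on independence and seed length]\label{t:lower}
There are constants $C,c>0$ with the following property. Let $n\ge C$, $s\ge n^C$, and $0<\eps\le c$, and put
$$
\Lambda\;\eqdef\;\min\big\{n,\ \eps^{-1}\sqrt{n}\,\log s\big\}.
$$
\begin{itemize}
\item[\emph{1.}] Some $\lfloor c\Lambda\rfloor$-wise uniform distribution on $\cube^n$ fails to $\eps$-fool a monotone formula of size at most $s$.
\item[\emph{2.}] If $r\le c\Lambda$ and $G\colon\cube^r\to\cube^n$ $\eps$-fools all monotone formulas of size at most $s$, then every De Morgan formula for $\mathsf{Cons}_G$ has depth greater than $\frac12\log s$, and hence size $s^{\Omega(1)}$.
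\end{itemize}
\end{theorem}

The proof is in Section~\ref{s:lower}. Like the reduction in \cite{KKM12}, it relies on Berkowitz's observation \cite{Ber82} that negations can be simulated on inputs of known Hamming weight. Like the example in \cite{BGP12}, it adds up small advantages gained on disjoint blocks. The factor $\log s$ comes from an additional ingredient, a communication protocol that tolerates a difference in weight of $\Omega(\log s)$ in each block. Combining the two theorems gives the following statements.

\begin{corollary}\label{c:tight}
For $n,s,\eps$ as in Theorem~\ref{t:lower}, the least $k$ such that all $k$-wise uniform distributions $\eps$-fool all monotone formulas of size at most $s$ is $\Theta(\min\{n,\ \eps^{-1}\sqrt{n}\log s\})$.
\end{corollary}

\begin{corollary}\label{c:nc}
Fix $0<\eps\le c$. Monotone $\mathsf{NC}^1$ is $\eps$-fooled by an explicit generator with seed length $O(\sqrt{n}\log^2 n\log\log n)$. If it is $\eps$-fooled by an explicit generator with seed length $O(\sqrt{n}\log n)$, then $\mathsf{NP}$ is not contained in non-uniform $\mathsf{NC}^1$.
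\end{corollary}

Our results do not cover monotone circuits of unrestricted depth. We return to this in Section~\ref{s:concluding}.

\section{Notation and basic facts}\label{s:notation}

We write $[n]=\{1,\ldots,n\}$, and $\log$ is the binary logarithm. For $x\in\cube^n$ and $I\subseteq[n]$, the restriction of $x$ to $I$ is $x_I$, and $|x_I|$ is its number of ones. For $Z\subseteq\cube^n$, we let $Z_I\eqdef\{x_I\mid x\in Z\}$.

\topic{Formulas and generators.} A \emph{De Morgan formula} is a binary tree with gates $\wedge$ and $\vee$ whose leaves are variables, negated variables, or constants. It is \emph{monotone} if no variable is negated. Its \emph{size} is the number of leaves. Circuits also have fan-in two. A De Morgan formula of size $s$ is equivalent to one of depth $O(\log s)$ \cite{Spi71}.

A generator $G\colon\cube^r\to\cube^n$ $\eps$-fools a function if its output on a uniform seed does. A family of generators is \emph{explicit} if the seed length $r\le n$ and the map $G$ can be computed in time $\mathsf{poly}(n)$, given the parameters. It $\eps$-fools \emph{monotone $\mathsf{NC}^1$} if, for every constant $a$ and all large $n$, it $\eps$-fools all monotone formulas of size at most $n^a$.

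\topic{Biased distributions.} For $0<p<1$, let $\mu_p$ be the distribution on $\cube^n$ whose bits are independent and equal to $1$ with probability $p$, and let $\mu\eqdef\mu_{1/2}$. A distribution $\nu$ is \emph{$k$-wise independent with bias $p$} if it agrees with $\mu_p$ on every set of at most $k$ coordinates. We allow $k\ge n$, in which case $\nu=\mu_p$. For $u\colon\cube^n\to\mathbb{R}$, we write $\nu(u)\eqdef\E_{x\sim\nu}[u(x)]$ and $\|u\|_\nu\eqdef\nu(u^2)^{1/2}$. The $p$-biased characters are
$$
\phi^p_S(x)\;\eqdef\;\prod_{i\in S}\frac{x_i-p}{\sqrt{p(1-p)}}\qquad (S\subseteq[n]).
$$

\begin{claim}\label{cl:bessel}
Let $\nu$ be $k$-wise independent with bias $p$, and let $\mathcal{S}$ be a family of subsets of $[n]$ such that $|S\cup T|\le k$ for all $S,T\in\mathcal{S}$. Then $\sum_{S\in\mathcal{S}}\nu(u\,\phi^p_S)^2\le\|u\|_\nu^2$ for every $u\colon\cube^n\to\mathbb{R}$.
\end{claim}

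\begin{proof}
For $S,T\in\mathcal{S}$, the product $\phi^p_S\phi^p_T$ depends on at most $k$ coordinates. Its mean under $\nu$ thus equals its mean under $\mu_p$, which is $1$ if $S=T$ and $0$ otherwise. So these characters are orthonormal in $L^2(\nu)$, and the claim is Bessel's inequality.
\end{proof}

\begin{claim}\label{cl:shift}
For every $f\colon\cube^n\to\cube$ and $|\delta|\le 1/4$, we have $|\mu_{1/2+\delta}(f)-\mu(f)|\le 2|\delta|\sqrt{n}$.
\end{claim}

\begin{proof}
Differentiating $\mu_p(f)=\sum_x f(x)\,p^{|x|}(1-p)^{n-|x|}$ with respect to $p$ gives the covariance of $f(x)$ and $|x|$ under $\mu_p$, divided by $p(1-p)$. The variance of $f$ is at most $1/4$, and that of $|x|$ is $np(1-p)$. By Cauchy--Schwarz, the derivative has absolute value at most $\frac12\sqrt{n/(p(1-p))}$. This is at most $2\sqrt{n}$ for $1/4\le p\le 3/4$.
\end{proof}

\topic{Formulas and protocols.} In Section~\ref{s:lower} we use the correspondence of Karchmer and Wigderson \cite{KW90} in both directions. Alice holds a string $x$ and Bob holds a string $y$. Protocols are deterministic, and their output is determined by the transcript.
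\begin{itemize}
\item[(KW1)] Suppose a De Morgan formula of depth $d$, known to both players, accepts $x$ and rejects $y$. With at most $d$ bits of communication, they can find a literal of the formula that is true on $x$ and false on $y$.
\item[(KW2)] Let $X,Y\subseteq\cube^n$. Suppose a protocol with at most $d$ bits finds, for every $(x,y)\in X\times Y$, an index $i$ with $x_i=1$ and $y_i=0$. Then some monotone formula of depth at most $d$ accepts all of $X$ and rejects all of $Y$.
\end{itemize}

\begin{claim}\label{cl:sums}
Let $m\le n$. Suppose Alice holds $a_1,\ldots,a_m$ and Bob holds $a'_1,\ldots,a'_m$, all in $\{0,\ldots,2n\}$, and that $\sum_j a_j>\sum_j a'_j$. With $O(\log n)$ bits they can find an index $j$ with $a_j>a'_j$.
\end{claim}

\begin{proof}
Each player encodes a number $a$ as $1^a0^{2n-a}$ and concatenates the $m$ encodings. Alice announces $\theta=\sum_j a_j$. The function ``at least $\theta$ ones'' accepts her string and rejects Bob's. It has a monotone formula of depth $O(\log n)$ \cite{AKS83, Val84}. By (KW1), the players find a position where Alice has $1$ and Bob has $0$. If this position lies in the $j$-th encoding, then $a_j>a'_j$.
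\end{proof}

\section{Truncating the monotone coupling: Proof of Theorem \ref{t:upper}}\label{s:upper}

Fix biases $0<p<q<1$ and an integer $t\ge 1$. Let $\nu$ and $\nu'$ be $2t$-wise independent distributions with biases $p$ and $q$, respectively. Define
$$
\rho\;\eqdef\;\sqrt{\frac{p(1-q)}{q(1-p)}}\;<\;1
\qquad\text{and}\qquad
A(x,y)\;\eqdef\;\sum_{|S|\le t}\rho^{|S|}\,\phi^p_S(x)\,\phi^q_S(y).
$$
Without the restriction $|S|\le t$, the sum would be the density, with respect to $\mu_p\times\mu_q$, of the usual monotone coupling. We only need the identity behind this fact: if $x_i=1$ and $y_i=0$, then
\begin{equation}\label{eq:cancel}
1+\rho\,\phi^p_{\{i\}}(x)\,\phi^q_{\{i\}}(y)\;=\;1-\rho\,\sqrt{\frac{1-p}{p}}\,\sqrt{\frac{q}{1-q}}\;=\;0.
\end{equation}

For $u,v\colon\cube^n\to\mathbb{R}$, let
\begin{equation}\label{eq:form}
B(u,v)\;\eqdef\;\E\big[u(x)A(x,y)v(y)\big]\;=\;\sum_{|S|\le t}\rho^{|S|}\,\nu(u\,\phi^p_S)\,\nu'(v\,\phi^q_S),
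\end{equation}
where $x\sim\nu$ and $y\sim\nu'$ are independent. Given a boolean function $g$, call the pair $(u,v)$ \emph{admissible for $g$} if $u$ vanishes outside $g^{-1}(1)$ and $v$ vanishes outside $g^{-1}(0)$. Let $N(g)$ be the least non-negative number such that
$$
|B(u,v)|\;\le\;N(g)\,\|u\|_\nu\,\|v\|_{\nu'}\qquad\text{for all $(u,v)$ admissible for $g$.}
$$
Thus $N(g)$ is the spectral norm of $A$ on the rectangle $g^{-1}(1)\times g^{-1}(0)$, with rows and columns weighted by $\nu$ and $\nu'$. If $g$ is constant, then $N(g)=0$. We next bound $N$ on a variable.

\begin{lemma}\label{l:leaf}
For every $i\in[n]$, we have $N(x_i)\le\rho^t$.
\end{lemma}

\begin{proof}
Suppose that $x_i=1$ and $y_i=0$. In the sum defining $A(x,y)$, pair each set $S$ such that $i\notin S$ and $|S|<t$ with the set $S\cup\{i\}$. By (\ref{eq:cancel}), the two terms of each pair cancel. The unpaired sets form the family $\mathcal{S}=\{S \mid i\notin S,\ |S|=t\}$. Therefore,
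$$
A(x,y)\;=\;\rho^t\sum_{S\in\mathcal{S}}\phi^p_S(x)\,\phi^q_S(y).
$$
If $(u,v)$ is admissible for the variable $x_i$, then only such pairs $(x,y)$ contribute to $B(u,v)$. By Cauchy--Schwarz and Claim~\ref{cl:bessel},
\[
|B(u,v)|\;=\;\rho^t\,\Big|\sum_{S\in\mathcal{S}}\nu(u\,\phi^p_S)\,\nu'(v\,\phi^q_S)\Big|\;\le\;\rho^t\,\|u\|_\nu\,\|v\|_{\nu'}.\qedhere
\]
\end{proof}

The next lemma is a special case of the rectangle inequality of \cite{LLS06}. We include its proof.

\begin{lemma}\label{l:gate}
If $f=g\wedge h$ or $f=g\vee h$, then $N(f)^2\le N(g)^2+N(h)^2$.
\end{lemma}

\begin{proof}
Let $(u,v)$ be admissible for $f=g\wedge h$. Put $v_1=(1-g)v$ and $v_2=gv$. Then $(u,v_1)$ is admissible for $g$. Also, $(u,v_2)$ is admissible for $h$, because $f(y)=0$ and $g(y)=1$ imply $h(y)=0$. The functions $v_1$ and $v_2$ have disjoint supports and sum to $v$, so $\|v_1\|_{\nu'}^2+\|v_2\|_{\nu'}^2=\|v\|_{\nu'}^2$. Hence
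$$
|B(u,v)|\;\le\;\|u\|_\nu\big(N(g)\|v_1\|_{\nu'}+N(h)\|v_2\|_{\nu'}\big)\;\le\;\sqrt{N(g)^2+N(h)^2}\;\|u\|_\nu\,\|v\|_{\nu'}.
$$
For $f=g\vee h$, split $u$ instead. The pair $(gu,v)$ is admissible for $g$, the pair $((1-g)u,v)$ is admissible for $h$, and the same calculation applies.
\end{proof}

We now turn the bound on the norm into a comparison of acceptance probabilities.

\begin{lemma}\label{l:compare}
Every monotone formula $f$ of size at most $s$ satisfies
$$
\nu(f)\;\le\;\nu'(f)+\sqrt{s}\,\rho^t.
$$
\end{lemma}

\begin{proof}
By Lemmas~\ref{l:leaf} and~\ref{l:gate} and induction on the formula, $N(f)\le\sqrt{s}\,\rho^t$. Let $\alpha=\nu(f)$ and $\beta=\nu'(f)$. It suffices to show that $\alpha-\beta\le N(f)$, and we may assume $\alpha>\beta$. Put
$$
\sigma=\sqrt{\alpha(1-\beta)}\qquad\text{and}\qquad\tau=\sqrt{\beta(1-\alpha)}.
$$
Then $\sigma^2-\tau^2=\alpha-\beta$, so $\sigma>\tau\ge0$. By the AM--GM inequality, $\sigma\le(\alpha+1-\beta)/2$ and $\tau\le(\beta+1-\alpha)/2$, so $\sigma+\tau\le1$.

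The pair $u=f$, $v=1-f$ is admissible for $f$, and $\|u\|_\nu\|v\|_{\nu'}=\sigma$. In (\ref{eq:form}), the empty set contributes $\alpha(1-\beta)=\sigma^2$. For the other sets, Claim~\ref{cl:bessel} gives
$$
\sum_{1\le|S|\le t}\nu(u\,\phi^p_S)^2\le\alpha(1-\alpha)
\qquad\text{and}\qquad
\sum_{1\le|S|\le t}\nu'(v\,\phi^q_S)^2\le\beta(1-\beta).
$$
By Cauchy--Schwarz and $\rho<1$, their total contribution is at most $\sigma\tau$ in absolute value. Thus
$$
\sigma^2-\sigma\tau\;\le\;B(u,v)\;\le\;N(f)\,\sigma.
$$
It follows that $\sigma-\tau\le N(f)$, and therefore $\alpha-\beta=(\sigma-\tau)(\sigma+\tau)\le N(f)$.
\end{proof}

We are ready to prove Theorem~\ref{t:upper}. Let $\kappa$ be a $2t$-wise uniform distribution, let $f$ be a monotone formula of size at most $s$, and let $0<\delta\le1/4$. Apply Lemma~\ref{l:compare} once with $(\nu,\nu')=(\kappa,\mu_{1/2+\delta})$ and once with $(\nu,\nu')=(\mu_{1/2-\delta},\kappa)$. In both cases $\rho^2=(1-2\delta)/(1+2\delta)\le e^{-4\delta}$. We obtain
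\begin{equation}\label{eq:window}
\mu_{1/2-\delta}(f)-\sqrt{s}\,e^{-2\delta t}\;\le\;\kappa(f)\;\le\;\mu_{1/2+\delta}(f)+\sqrt{s}\,e^{-2\delta t}.
\end{equation}
By Claim~\ref{cl:shift},
$$
|\kappa(f)-\mu(f)|\;\le\;2\delta\sqrt{n}+\sqrt{s}\,e^{-2\delta t}.
$$
For $\delta=\eps/(4\sqrt{n})$ and $t=\lceil\eps^{-1}\sqrt{n}\,\ln(4s/\eps^2)\rceil$, each term on the right is at most $\eps/2$. This proves the first statement.

For the generator, let $k=2t$. If $k\ge n$, use the identity map. Otherwise use the standard $k$-wise uniform distribution (see \cite{HH24}): the seed describes a polynomial of degree less than $k$ over the field with $2^{\lceil\log n\rceil}$ elements, and the output lists the first bit of its value at each of $n$ distinct points. The seed length is $k\lceil\log n\rceil$, and Theorem~\ref{t:upper} follows.

\begin{remark}[Functions with a wider threshold]
Inequality \emph{(\ref{eq:window})} does not involve $n$, so less independence is needed if $\mu_p(f)$ varies slowly with $p$. For example, the recursive majority-of-three function of height $h$ has $n=3^h$ variables and a monotone formula of size $5^h$. Here $\mu_p(f)$ is the $h$-th iterate of $3p^2-2p^3$, whose derivative is at most $(3/2)^h$. For constant error, independence $O(h\,(3/2)^h)=O(n^{0.37})$ therefore suffices.
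\end{remark}

\section{Building monotone distinguishers: Proof of Theorem \ref{t:lower}}\label{s:lower}

Both items follow from one construction, which we describe as a protocol. If $|y_I|\le|x_I|$, then from any position of $I$ where $x$ and $y$ differ, the players can quickly find one where $x_i>y_i$. Our first lemma lets them reach such a set $I$ when Bob's string is slightly heavier than Alice's.

\begin{lemma}\label{l:ties}
Let $D=2^R$ for an integer $R\ge0$, and let $m=4D\le n$. Alice holds non-negative integers $a_1,\ldots,a_m$ and Bob holds non-negative integers $a'_1,\ldots,a'_m$, each list with sum at most $n$. For $P\subseteq[m]$, put $\Delta(P)\eqdef\sum_{j\in P}(a'_j-a_j)$, and suppose that $\Delta([m])<D$. With $O(D+\log n)$ bits, the players can find one of the following.
\begin{itemize}
\item[\emph{1.}] An index $j$ with $a_j>a'_j$.
\item[\emph{2.}] A set $J\subseteq[m]$ with $|J|\ge m/2$ and $\Delta(J)\le0$.
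\end{itemize}
\end{lemma}

\begin{proof}
Write $a(P)=\sum_{j\in P}a_j$ and $a'(P)=\sum_{j\in P}a'_j$. The protocol begins with rounds $e=0,\ldots,R-1$. At the start of round $e$ there is a family of disjoint \emph{active} sets, known to both players. Each active set $P$ has size $2^e$ and satisfies $\Delta(P)\equiv0\pmod{2^e}$. Initially, all singletons are active.

In round $e$, for each active set $P$, the players exchange the binary digits of weight $2^e$ in $a(P)$ and $a'(P)$. The lower digits agree, so this tells them whether $2^{e+1}$ divides $\Delta(P)$. If it does not, $P$ is \emph{rejected}. If the number of remaining active sets is odd, the first of them is \emph{set aside}. The others are merged in pairs, in a fixed order, to form the active sets of the next round. This preserves the invariant. The rounds use at most $\sum_{e}2m/2^e\le4m$ bits in total.

Let $J$ be the union of the sets that are active at the end. Then $[m]$ is partitioned into $J$, the rejected sets, and the sets that were set aside. We have the following facts.
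\begin{itemize}
\item[(a)] $\Delta(J)$ is a multiple of $D$.
\item[(b)] If $P$ was rejected, then $\Delta(P)$ is an odd multiple of $|P|$.
\item[(c)] The sets that were set aside have total size at most $\sum_{e<R}2^e<D$.
\end{itemize}

The players now exchange $a(J)$ and $a'(J)$. If $\Delta(J)\le0$ and $|J|\ge m/2$, they output $J$. If $\Delta(J)>0$, then $\Delta(J)\ge D$ by (a). So $\Delta([m]\setminus J)<0$, and Claim~\ref{cl:sums} finds an index as in item~1.

In the remaining case $|J|<m/2=2D$, and by (c) the rejected sets have total size greater than $D$. For each part $P$ of the partition, let $\lambda(P)=|P|$ if $P$ was rejected, and $\lambda(P)=0$ otherwise. Then
$$
\sum_P\lambda(P)\;>\;D\;>\;\sum_P\Delta(P).
$$
Applying Claim~\ref{cl:sums} to the numbers $a(P)+\lambda(P)$ and $a'(P)$, the players find a part with $\Delta(P)<\lambda(P)$. This part satisfies $\Delta(P)<0$: that is immediate if $\lambda(P)=0$, and follows from (b) otherwise. A further application of Claim~\ref{cl:sums} finds $j\in P$ with $a_j>a'_j$.
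\end{proof}

For an integer $b\le n$, divide the first $b\lfloor n/b\rfloor$ coordinates into consecutive \emph{blocks} of length $b$. Call a distribution with support $Z\subseteq\cube^n$ \emph{$(b,d)$-recognizable} if, for every non-empty subset $I$ of a block, the projection $Z_I$ has at most $2^{b/8}$ elements and is the set of strings accepted by a De Morgan formula of depth at most $d$.

\begin{lemma}\label{l:distinguish}
There are constants $C_1\ge1$ and $0<c_1\le1$ such that the following holds for all large $n$. Let $D\ge1$ be a power of two, let $w\ge8$ be an integer, and suppose that $b=4Dw$ satisfies $\sqrt{n}\le b\le n$. For every $(b,d)$-recognizable distribution $\nu$, there is a monotone formula $f$ of depth at most $d+C_1(D+\log n)$ such that
$$
|\nu(f)-\mu(f)|\;\ge\;c_1\min\{1,\ D\sqrt{n}/b\}.
$$
\end{lemma}

\begin{proof}
Let $Z$ be the support of $\nu$, let $\ell=\lfloor n/b\rfloor$, and let $n'=\ell b\ge n/2$. Write $W(x)$ for the number of ones among the first $n'$ coordinates of $x$. Divide each block into $4D$ \emph{pieces} of length $w$. A \emph{window} is a union of at least $2D$ pieces of a single block. With $\theta=\lceil n'/2\rceil$, define
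\begin{align*}
X&\eqdef\{x\in Z\mid W(x)\ge\theta\},\\
Y&\eqdef\{y\in\cube^n\mid W(y)<\theta+\ell D,\text{ and }y_I\notin Z_I\text{ for every window }I\}.
\end{align*}
Given $x\in X$ and $y\in Y$, the players find an index $i$ with $x_i=1$ and $y_i=0$ as follows.
\begin{itemize}
\item[(1)] We have $W(x)+\ell D>W(y)$. Applying Claim~\ref{cl:sums} to the numbers $|x_Q|+D$ and $|y_Q|$, where $Q$ ranges over the blocks, they find a block $Q$ with $|y_Q|-|x_Q|<D$.
\item[(2)] They apply Lemma~\ref{l:ties} to the weights of $x$ and $y$ on the pieces of $Q$. If they get a piece on which $x$ has more ones than $y$, they finish by applying Claim~\ref{cl:sums} to its bits. Otherwise they get a window $I$ with $|y_I|\le|x_I|$.
\item[(3)] The formula for $Z_I$ accepts $x_I$ and rejects $y_I$. By (KW1), with at most $d$ bits they find $i\in I$ with $x_i\ne y_i$, together with these two values. If $x_i=1$, they are done. If not, then $|x_{I\setminus\{i\}}|>|y_{I\setminus\{i\}}|$, and they finish by Claim~\ref{cl:sums}.
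\end{itemize}
The protocol uses $d+O(D+\log n)$ bits. By (KW2), there is a monotone formula $g$ of at most this depth that accepts $X$ and rejects $Y$. (If one of these sets is empty, take a constant.) Let $h$ be a monotone formula of depth $O(\log n)$ for the predicate $W(x)\ge\theta$. We show that $g$ or $h$ is the required formula.

There are at most $\ell\,2^{4D}\le n2^{b/8}$ windows, and each has at least $b/2$ coordinates. So the probability that a uniform $y$ satisfies $y_I\in Z_I$ for some window $I$ is at most
$$
\eta\;\eqdef\;n2^{b/8}\cdot2^{b/8-b/2}\;=\;n2^{-b/4}.
$$
Let $\pi\eqdef\Pr_{y\sim\mu}[\theta\le W(y)<\theta+\ell D]$. Since $g$ accepts $X$, we have $\nu(g)\ge\nu(h)$. Since $g$ rejects $Y$, we have $\mu(g)\le\mu(h)-\pi+\eta$. Consequently,
\begin{equation}\label{eq:advantage}
\big(\nu(g)-\mu(g)\big)+\big(\mu(h)-\nu(h)\big)\;\ge\;\pi-\eta.
\end{equation}

By Stirling's formula, $\Pr_{y\sim\mu}[W(y)=\theta+j]=\Omega(1/\sqrt{n'})$, uniformly over the integers $0\le j\le\sqrt{n'}$. Using $\ell/\sqrt{n'}=\sqrt{n'}/b$, we get
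$$
\pi\;=\;\Omega\big(\min\{1,\ \ell D/\sqrt{n'}\}\big)\;=\;\Omega\big(\min\{1,\ D\sqrt{n}/b\}\big).
$$
In particular $\pi=\Omega(1/\sqrt{n})$, while $\eta\le n2^{-\sqrt{n}/4}$. Hence $\eta\le\pi/2$ for large $n$, and one of the two differences in (\ref{eq:advantage}) is at least $\pi/4$.
\end{proof}

We now choose the parameters for Theorem~\ref{t:lower}. Let $c=c_1/(3200\,C_1)$, and let $C\ge 4C_1$ be a sufficiently large constant. Given $n,s,\eps$ as in the theorem, let $D$ be the largest power of two not exceeding $\min\{\sqrt{n},\ (\log s)/(4C_1)\}$. Note that $D\ge1$, since $s\ge n^{4C_1}$. Put
$$
b_0=\min\Big\{n,\ \frac{c_1D\sqrt{n}}{2\eps}\Big\},\qquad w=\Big\lfloor\frac{b_0}{4D}\Big\rfloor,\qquad b=4Dw.
$$
As $\eps\le c_1/4$, we have $b_0\ge\min\{n,\ 2D\sqrt{n}\}$. So $b_0\ge D\sqrt{n}$ and $b_0\ge2\sqrt{n}$. It follows that $w\ge\lfloor\sqrt{n}/4\rfloor\ge8$, that $b_0/2\le b\le b_0$, and that $\sqrt{n}\le b\le n$.

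If $D>\sqrt{n}/2$, then $b_0>n/2$. Otherwise $D>(\log s)/(8C_1)$, by the maximality of $D$. In both cases $b_0\ge c_1\Lambda/(16C_1)$, and therefore
\begin{equation}\label{eq:block}
b\;\ge\;100\,c\Lambda.
\end{equation}

Apply Lemma~\ref{l:distinguish} with $d=\frac12\log s$. Both $C_1D$ and $C_1\log n$ are at most $\frac14\log s$, so the resulting formula has depth at most $\log s$ and size at most $s$. Its advantage is at least $\min\{c_1,2\eps\}>\eps$. We conclude:
\begin{itemize}
\item[($\star$)] No $(b,\frac12\log s)$-recognizable distribution $\eps$-fools all monotone formulas of size at most $s$.
\end{itemize}

\topic{Item 1: bounded independence.} Let $k=\lfloor b/100\rfloor$, which is at least $\lfloor c\Lambda\rfloor$ by (\ref{eq:block}). We use the Gilbert--Varshamov argument. Choose vectors $v_1,\ldots,v_b\in\mathbb{F}_2^{\lfloor b/8\rfloor}$ one at a time, so that none is a sum of fewer than $k$ earlier vectors, the empty sum included. This is possible because, for large $b$, the number of such sums is at most
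$$
\sum_{j\le b/100}\binom{b}{j}\;\le\;(100e)^{b/100}\;<\;2^{0.09b}\;<\;2^{\lfloor b/8\rfloor}.
$$
Any $k$ of the vectors are linearly independent. So for uniform $z\in\mathbb{F}_2^{\lfloor b/8\rfloor}$, the string $(\langle v_1,z\rangle,\ldots,\langle v_b,z\rangle)$ is $k$-wise uniform.

Let $\nu$ place an independent copy of this string on each block, and independent uniform bits on the remaining coordinates. Then $\nu$ is $k$-wise uniform. The projection of its support onto a subset of a block is a linear space with at most $2^{b/8}$ elements. Membership in this space is a conjunction of at most $n$ parity checks, which has De Morgan depth at most $3\lceil\log n\rceil\le\frac12\log s$. Thus $\nu$ is $(b,\frac12\log s)$-recognizable, and item~1 follows from ($\star$).

\topic{Item 2: arbitrary generators.} Let $Z$ be the range of $G$. By (\ref{eq:block}), every projection of $Z$ has at most $2^r\le2^{b/8}$ elements. Suppose that $\mathsf{Cons}_G$ has a De Morgan formula of depth at most $\frac12\log s$. Fixing $I$, and setting the bits of $z$ outside $I$ to $0$, gives a formula of at most this depth for $Z_I$. The output distribution of $G$ is then $(b,\frac12\log s)$-recognizable, contrary to ($\star$). This proves the bound on the depth. The bound on the size follows from \cite{Spi71}, and Theorem~\ref{t:lower} is proved.

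\topic{The corollaries.} The lower bound in Corollary~\ref{c:tight} is item~1. For the upper bound, $k=n$ always suffices. If $\Lambda<n$, then $1/\eps^2<n\le s$, and the bound in Theorem~\ref{t:upper} is $O(\Lambda)$.

For the first part of Corollary~\ref{c:nc}, take $s=n^{\lceil\log\log n\rceil}$ in Theorem~\ref{t:upper}. For the second part, suppose that the seed length is $r=O(\sqrt{n}\log n)$. For every sufficiently large constant $a$, the choice $s=n^a$ gives $r\le c\Lambda$ for all large $n$. By item~2, $\mathsf{Cons}_G$ then requires depth greater than $\frac a2\log n$. Since $a$ is arbitrary, this language in $\mathsf{NP}$ has no formulas of depth $O(\log n)$.

\section{Concluding remarks}\label{s:concluding}

We end with two open questions and a reformulation of Theorem~\ref{t:upper}.

\topic{Monotone circuits.} Is there an explicit generator with seed length $o(n)$ and small constant error for polynomial-size monotone circuits of unrestricted depth? When Lemma~\ref{l:gate} is applied to a circuit, it charges each variable once for every path from that variable to the output. Our bound therefore depends on the number of such paths, and it is trivial once there are $2^{\sqrt{n}}$ of them. We do not know whether $\widetilde{O}(\sqrt{n})$-wise independence suffices for circuits.

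\topic{The remaining logarithm.} The seed lengths in Theorems~\ref{t:upper} and~\ref{t:lower} differ by a factor $O(\log n)$. By the proof of Claim~\ref{cl:bessel}, a $2t$-wise uniform distribution carries $\binom{n}{t}$ orthonormal functions, so its support has at least that size. Together with Corollary~\ref{c:tight}, this shows that bounded independence alone cannot remove the factor for polynomial size and constant error. A different generator might.

\topic{Sandwiching polynomials.} By linear programming duality \cite{Baz09, BGP12}, Theorem~\ref{t:upper} says that every monotone formula $f$ of size $s$ has real polynomials $P^-\le f\le P^+$ on $\cube^n$, of degree $O(\eps^{-1}\sqrt{n}\log(s/\eps))$, whose means under $\mu$ are within $\eps$ of $\mu(f)$. Our proof works with distributions only. It would be useful to have a direct construction of these polynomials from the formula.

\end{document}
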